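\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=3cm]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumitem}

\DeclareMathOperator{\dom}{Dom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inc}{inc}
\DeclareMathOperator{\Ex}{Ex}
\newcommand{\LO}{\mathcal{T}}
\newcommand{\MM}{\mathcal{M}_0}
\newcommand{\uM}{\underline{\mathbb{M}}}
\newcommand{\uk}{\underline{k}}
\newcommand{\ud}{\underline{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}^1}
\newcommand{\En}{\mathcal{E}}
\newcommand{\cell}{\mathsf{C}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

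\title{Dynamics of Global Viscosity Solutions for Tonelli Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\LO$ be the Lax-Oleinik operator of a time-periodic Tonelli Hamiltonian on a closed manifold of dimension $d$. S.~Charfi represented the non-wandering set of $\LO$ by dominated maps on a space of generalized static classes. We strengthen this representation into a conjugacy: $\LO$ acts by composition with an isometry of that space.

We then determine all the dynamical systems that occur as $\omega$-limit sets of $\LO$. They are the finite cycles if $d=1$, the odometers if $d=2$, and all the minimal rotations of compact metrizable groups if $d\geq3$. Each of them occurs for a $C^\infty$ Hamiltonian. In particular, global solutions can be quasi-periodic with an arbitrary irrational frequency, which answers a question of Charfi.

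The same construction gives, on every closed manifold of dimension at least $4$, an autonomous $C^\infty$ Tonelli Lagrangian whose quotient Aubry set is a circle. This answers Mather's problem on total disconnectedness in the negative. The bound on the dimension is optimal.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

Throughout the paper, $M$ is a connected closed manifold of dimension $d\geq 1$, the space $\mathcal{C}(M,\R)$ carries the uniform norm, and $\TT=\R/\Z$. To a Tonelli Hamiltonian $H:\TT\times T^*M\to\R$ with Ma\~n\'e critical value $\alpha_0$ we attach the equation
\begin{equation}\label{HJ}
\partial_tu+H(t,x,\partial_xu)=\alpha_0 .
\end{equation}
The Lax-Oleinik operator $\LO$ sends the value at time $0$ of a viscosity solution to its value at time $1$. We ask what the orbits of $\LO$ can do in the long run.

For autonomous Hamiltonians they converge, by a theorem of A.~Fathi \cite{Fathi}. A.~Fathi and J.~N.~Mather \cite{FM} showed that this fails for time-periodic ones. On the circle, P.~Bernard and J.-M.~Roquejoffre \cite{BR} proved that every orbit is asymptotic to a periodic one.

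In any dimension, S.~Charfi \cite{Ch1} identified the non-wandering set $\Omega(\LO)$ with the set of global solutions of \eqref{HJ}, those defined for all real times. Extending the formula of G.~Contreras, R.~Iturriaga and H.~S\'anchez-Morgado \cite{CIS} for fixed points, the main theorem of \cite{Ch1} writes the elements of $\Omega(\LO)$ as
\begin{equation}\label{Rep}
v=\inf_{y\in\uM}\{v(y)+\uk(y,\cdot)\},
\end{equation}
where $\uk$ is a generalized Peierls barrier and $\uM$ is a set of generalized static classes. This describes $\Omega(\LO)$ as a set. The periodicity and uniform recurrence results that \cite{Ch1} derives from it require the flow on the Mather set to be periodic or uniformly recurrent. In the sequel \cite{Ch2}, Charfi constructed a recurrent non-periodic solution whenever $d\geq2$, and showed that $\omega$-limit sets are factors of odometers when the Mather set consists of orbits with integer periods. That paper asks whether anything more intricate than an odometer can occur.

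This question turns out to be close to an older one. Mather \cite{Ma04} asked whether the quotient Aubry set of a $C^\infty$ Tonelli Lagrangian is always totally disconnected; we use the formulation of \cite[Section 1]{FFR}. A.~Fathi, A.~Figalli and L.~Rifford \cite{FFR}, extending work of Mather, proved that this holds for autonomous systems in dimension at most $3$. It also holds for mechanical Lagrangians in all dimensions \cite{So,FFR}. The counterexamples of \cite{Ma04}, which rely on the phenomenon found by H.~Whitney \cite{Wh}, have only finitely many derivatives.

\subsection{Main Results}

Let $\MM\subset M$ be the time-zero projected Mather set, $\varphi:\MM\to\MM$ the homeomorphism induced by the time-one Lagrangian flow, and $h^n$ the normalized minimal action in time $n$. The space $\uM$ is the metric quotient of $\MM$ for the pseudometric $\ud(x,y)=\uk(x,y)+\uk(y,x)$. These objects are recalled in Section \ref{SecTools}. We write $\dom(Y,k)$ for the set of maps $\psi:Y\to\R$ such that $\psi(y)-\psi(x)\leq k(x,y)$ for all $x,y\in Y$. We choose a fixed point $u_*$ of $\LO$ and set
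\[
k_*(x,y)=\uk(x,y)-u_*(y)+u_*(x).
\]
Our first result adds the dynamics to \eqref{Rep}.

\begin{theo}\label{ThmConj}
Let $H$ be any time-periodic Tonelli Hamiltonian.
\begin{enumerate}
\item The barrier is the non-increasing limit, uniform on $\MM\times M$,
\[
\uk(x,y)=\lim_{n\to\infty}\big[h^n(\varphi^{-n}x,y)-h^n(\varphi^{-n}x,x)\big].
\]
\item The map $\varphi$ induces an isometry $\sigma$ of the compact metric space $(\uM,\ud)$, and $k_*$ induces a $\sigma$-invariant map on $\uM\times\uM$.
\item The map $v\mapsto\psi=(v-u_*)_{|\MM}$ is an isometric bijection from $\Omega(\LO)$ onto $\dom(\uM,k_*)$. It conjugates $\LO$ to $\psi\mapsto\psi\circ\sigma^{-1}$. Thus
\[
\LO^nv=u_*+\min_{y\in\MM}\{\psi(\varphi^{-n}y)+k_*(y,\cdot)\}\qquad\text{for all }n\in\Z.
\]
\item The $d/2$-dimensional Hausdorff measure of $(\uM,\ud)$ is zero.
\end{enumerate}
\end{theo}

The uniform recurrence obtained in \cite[Corollary 1.9]{Ch1} under an assumption on the Mather set therefore always holds, along a suitable sequence.

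\begin{cor}\label{CorRigid}
For every time-periodic Tonelli Hamiltonian, there are integers $p_n\to+\infty$ such that $\LO^{p_n}$ converges to the identity uniformly on $\Omega(\LO)$.
\end{cor}

Our main result says exactly which dynamics this representation can carry. A \emph{minimal rotation} is a translation with dense orbits of a compact metrizable abelian group. It is an \emph{odometer} if the group is totally disconnected; finite cycles are included.

\begin{theo}\label{ThmMain}
For a homeomorphism $R$ of a non-empty compact metric space, the following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item $R$ is conjugate to $\LO_{|\omega(u)}$ for some Tonelli Hamiltonian on $\TT\times T^*M$ and some $u\in\mathcal{C}(M,\R)$.
\item The same holds with a Hamiltonian of class $C^\infty$ and with $u\in\Omega(\LO)$.
\item $R$ is conjugate to a finite cycle if $d=1$, to an odometer if $d=2$, and to a minimal rotation if $d\geq3$.
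\end{enumerate}
\end{theo}

The restriction for $d=1$ is the theorem of \cite{BR}, and our examples for $d=2$ follow the idea of \cite{Ch2}. That compact $\omega$-limit sets of non-expanding maps are minimal and isometric is classical, see \cite{DS}. The new points are the restriction for $d=2$ and, above all, the realization for $d\geq3$. They answer the question of \cite{Ch2} in every dimension.

\begin{cor}\label{CorDense}
If $d\leq2$, the periodic points of $\LO$ are dense in $\Omega(\LO)$. If $d\geq3$, then for every irrational $\lambda$ some $C^\infty$ Tonelli Hamiltonian has a global solution $u(t,x)=\mathcal{U}(t,\lambda t,x)$, with $\mathcal{U}$ continuous on $\TT\times\TT\times M$, such that $u(0,\cdot)$ is not a limit of periodic points of $\LO$.
\end{cor}

With frequency zero, the construction settles Mather's problem in all the dimensions left open by \cite{FFR}.

\begin{theo}\label{ThmMather}
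If $d\geq4$, there is an autonomous $C^\infty$ Tonelli Lagrangian on $TM$ whose quotient Aubry set is homeomorphic to a circle.
\end{theo}

Our examples use flat functions, and we make no claim about real-analytic Hamiltonians.

\subsection{Structure of the Article}

Section \ref{SecTools} states the results that we quote. Section \ref{SecAction} proves Theorem \ref{ThmConj} and the restrictions in Theorem \ref{ThmMain}. Section \ref{SecLock} reduces the realization problem to an inequality on the pseudo-orbits of a diffeomorphism. Section \ref{SecConstr}, the core of the paper, constructs a smooth diffeomorphism of $\R^3$ satisfying this inequality. Section \ref{SecAppl} proves Corollary \ref{CorDense} and Theorem \ref{ThmMather}.

\section{Preliminary Tools and Properties}\label{SecTools}

A Hamiltonian is \emph{Tonelli} if it is $C^2$, fibrewise superlinear with positive definite fibrewise Hessian, and its flow is complete. Let $L$ be its Lagrangian. Then $-\alpha_0$ is the minimum of $\int L\,d\mu$ over the compactly supported invariant probability measures on $\TT\times TM$. The Mather set is the union of the supports of the minimizers, and $\MM$ is the projection to $M$ of its slice at time $0$. It is compact and non-empty, and Mather's graph theorem shows that $\varphi$ is a well-defined homeomorphism \cite{Ma91}. For $t>0$ we set
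\[
h^t(x,y)=\inf_{\gamma(0)=x,\ \gamma(t)=y}\int_0^t\big(L(\tau,\gamma,\dot\gamma)+\alpha_0\big)\,d\tau,
\qquad
\LO^tu(y)=\min_{x\in M}\{u(x)+h^t(x,y)\},
\]
and $\LO=\LO^1$. We have $\LO h^n(x,\cdot)=h^{n+1}(x,\cdot)$. The maps $h^t$, $t\geq1$, are equi-Lipschitz, and $h^1$ is semiconcave with a linear modulus, see \cite{Be}.

\begin{theo}[\cite{Ch1}; item 3 goes back to \cite{BR}]\label{ThmKnown}
\begin{enumerate}
\item $\Omega(\LO)$ is the set of values at time $0$ of global solutions, that is, of maps having a full backward orbit under $\LO$. It contains a fixed point, and $\LO$ restricts to a bijection of it.
\item For every $u\in\mathcal{C}(M,\R)$, the set $\omega(u)$ is a compact minimal subset of $\Omega(\LO)$. It contains $u$ if $u\in\Omega(\LO)$.
\item For $v\in\Omega(\LO)$, $x\in\MM$ and $n\geq1$,
\begin{equation}\label{Calib}
\LO^nv(\varphi^nx)=v(x)+h^n(x,\varphi^nx).
\end{equation}
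\item The generalized Peierls barrier $\uk:\MM\times M\to\R$ is continuous, and
\begin{equation}\label{kMax}
\uk(x,y)=\max_{v\in\Omega(\LO)}\{v(y)-v(x)\}.
\end{equation}
\item Restriction to $\MM$ is a bijection from $\Omega(\LO)$ onto $\dom(\MM,\uk)$. Its inverse is $\psi\mapsto\min_{y\in\MM}\{\psi(y)+\uk(y,\cdot)\}$.
\end{enumerate}
\end{theo}

The reader may take \eqref{kMax} as the definition of $\uk$. Both maps in item 5 are $1$-Lipschitz for the uniform norms, so they are isometries.

\begin{lem}[Ferry's lemma, {\cite[Appendix A]{FFR}}]\label{Ferry}
Let $p>1$, and let $\Psi$ be a map from a subset of $M$ to a metric space such that $\dist(\Psi x,\Psi y)\leq C\dist(x,y)^p$. Then its image has zero $d/p$-dimensional Hausdorff measure.
\end{lem}

For $\theta\in\TT$, we write $|\theta|$ for the distance to $0$. The letter $C$ denotes constants that may change from line to line.

\section{Action of $\LO$ on the Generalized Static Classes}\label{SecAction}

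The limit in Theorem \ref{ThmConj} is a Busemann function; see \cite{Co} for such functions in weak-KAM theory. The proof of item 4 adapts the quadratic estimate of \cite{Ma93} and its use in \cite{FFR}.

\begin{proof}[Proof of Theorem \ref{ThmConj}]
1. Let $B_n(x,y)=h^n(\varphi^{-n}x,y)-h^n(\varphi^{-n}x,x)$. By \eqref{Calib}, we have $h^n(\varphi^{-n}x,x)=u_*(x)-u_*(\varphi^{-n}x)$. With the triangular inequality for $h$, this gives $B_{n+1}\leq B_n$. It also gives
\begin{equation}\label{Bn}
\LO\big(u_*(x)+B_n(x,\cdot)\big)=u_*(\varphi x)+B_{n+1}(\varphi x,\cdot).
\end{equation}
For $v\in\Omega(\LO)$, identity \eqref{Calib} applied to $\LO^{-n}v$ yields $v(y)-v(x)\leq B_n(x,y)$. Hence $B=\lim B_n$ exists and $B\geq\uk$. The convergence is uniform in $y$ by equicontinuity. Passing to the limit in \eqref{Bn}, we see that $B(x,\cdot)$ has a full backward orbit, so it lies in $\Omega(\LO)$. Since $B(x,x)=0$, formula \eqref{kMax} gives $B\leq\uk$. The convergence is uniform on $\MM\times M$ by Dini's theorem.

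2 and 3. Subtracting \eqref{Calib} for $u_*$ from \eqref{Calib} for $v$, we get
\begin{equation}\label{Koop}
(\LO v-u_*)(\varphi x)=(v-u_*)(x)\qquad(x\in\MM).
\end{equation}
By \eqref{kMax}, $k_*(x,y)$ is the maximum of $(v-u_*)(y)-(v-u_*)(x)$ over $v\in\Omega(\LO)$. So on $\MM$ the map $k_*$ is non-negative, satisfies the triangular inequality, and is $\varphi$-invariant by \eqref{Koop}. Moreover $\ud(x,y)=k_*(x,y)+k_*(y,x)$. Thus $\varphi$, $k_*$ and the $k_*$-dominated maps descend to $\uM$, which is compact because $\ud$ is continuous. Item 3 follows from \eqref{Koop} and item 5 of Theorem \ref{ThmKnown}.

4. Let $x,y\in\MM$. For $v\in\Omega(\LO)$ we have $v(x)+h^1(x,\varphi x)=\LO v(\varphi x)\leq v(y)+h^1(y,\varphi x)$. Hence $\uk(y,x)\leq h^1(y,\varphi x)-h^1(x,\varphi x)$. Adding $\uk(x,y)\leq B_1(x,y)$, we obtain
\[
\ud(x,y)\leq D_x(y)-D_x(x),\qquad D_x=h^1(\varphi^{-1}x,\cdot)+h^1(\cdot,\varphi x).
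\]
On $M$ we have $D_x\geq u_*(\varphi x)-u_*(\varphi^{-1}x)=D_x(x)$. The maps $D_x$ are uniformly semiconcave, so $D_x(y)-D_x(x)\leq C\dist(x,y)^2$. Lemma \ref{Ferry} concludes.
\end{proof}

Let $\mathbb{G}$ be the closure of $\{\sigma^n\}_{n\in\Z}$ in the isometry group of $\uM$. It is a compact metrizable abelian group. By Theorem \ref{ThmConj} it acts continuously on $\Omega(\LO)$, and $\sigma$ acts as $\LO$.

\begin{proof}[Proof of Corollary \ref{CorRigid}]
By compactness of $\mathbb{G}$, there are $p_n\to+\infty$ such that $\sigma^{p_n}\to\mathrm{id}$. The elements of $\dom(\uM,k_*)$ are $1$-Lipschitz for $\ud$. Hence $\Vert\LO^{p_n}v-v\Vert_\infty\leq\max_{x}\ud(x,\sigma^{p_n}x)$ for all $v\in\Omega(\LO)$.
\end{proof}

\begin{proof}[Proof of (i)$\Rightarrow$(iii) in Theorem \ref{ThmMain}]
The minimal set $\omega(u)$ is an orbit of $\mathbb{G}$. So $\LO_{|\omega(u)}$ is a minimal rotation of a quotient of $\mathbb{G}$ by a closed subgroup. If $d\leq2$, then $\uM$ has zero one-dimensional Hausdorff measure, hence is totally disconnected. The identity component of $\mathbb{G}$ then fixes every point of $\uM$, so it is trivial. Thus $\mathbb{G}$ is profinite, and so are its quotients. If $d=1$, the main theorem of \cite{BR} says that $\omega(u)$ is a periodic orbit.
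\end{proof}

\section{Realization by Locked Frequencies}\label{SecLock}

\begin{defi}
A \emph{model} on $M$ consists of a smooth $1$-periodic vector field $X(t,x)$ and a smooth map $W:M\to[0,\infty)$. We write $f_t$ for the flow of $X$ from time $0$ to time $t$, and $f=f_1$. We require that $K=W^{-1}(0)$ be non-empty and that $f(K)=K$. For a model on $\R^3$, we also require that $X$ have compact support and that $W\geq1$ outside a compact set.

A \emph{chain} is a sequence of points $(x_0,\dots,x_\ell)$. Its \emph{energy} is
\[
\En=\sum_{0\leq t<\ell}\En_t,\qquad \En_t=\dist(f(x_t),x_{t+1})^2+W(x_t).
\]
A non-empty, invariant, open and closed subset $K'$ of $K$ \emph{locks the frequency} $\lambda\in\TT$ if there are a map $\chi:K'\to\TT$ and a constant $C$ such that
\begin{equation}\label{Lock}
|\chi(x_\ell)-\chi(x_0)-\ell\lambda|\leq C\,\En
\end{equation}
for every chain, of any length, with both ends in $K'$.
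\end{defi}

\begin{rem}\label{RemConf}
Inequality \eqref{Lock} implies $\chi\circ f=\chi+\lambda$. It suffices to check it for small $\En$, since its left side is bounded. Moreover, a chain of small enough energy with both ends in $K$, one of them in $K'$, stays in any prescribed neighbourhood of $K'$. Indeed all its points are close to $K$, and $K'$ and $K\setminus K'$ are disjoint compact invariant sets.
\end{rem}

Fix a non-zero smooth map $\beta\geq0$ supported in $(0,1)$. Given a model, we set $V(t,x)=\beta(t)W(f_t^{-1}x)$ for $t\in[0,1]$ and extend $V$ periodically. We add this potential to Ma\~n\'e's Lagrangian:
\begin{equation}\label{Lag}
L=\tfrac12|v-X(t,x)|^2+V(t,x),\qquad H=\tfrac12|p|^2+p(X(t,x))-V(t,x).
\end{equation}
The flow is complete because $|\partial_tH|\leq C+H$. So $H$ is a $C^\infty$ Tonelli Hamiltonian.

\begin{lem}\label{LemModel}
For a model on $M$, we have $\alpha_0=0$, $\MM\subset K$, and $\varphi=f$ on $\MM$. The set $\MM$ meets every non-empty compact invariant subset of $K$. Moreover $h^n(x,f^nx)=0$ for $x\in K$, and
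\begin{equation}\label{Action}
\dist(f(x),y)^2+W(x)\leq C\,h^1(x,y)\qquad(x,y\in M).
\end{equation}
\end{lem}

\begin{proof}
We have $L\geq0$, and the complete curves of zero action are the orbits of $X$ that lie in $K$ at time $0$. They are minimizers, hence extremals. So $\alpha_0=0$, and the minimizing measures are the suspensions of the $f$-invariant probability measures on $K$. This proves everything but \eqref{Action}.

Let $\gamma:[0,1]\to M$ join $x$ to $y$ with action $\mathcal{A}$, and set $\tilde\gamma(t)=f_t^{-1}\gamma(t)$. Then $|\dot{\tilde\gamma}|\leq C|\dot\gamma-X|$, so $\dist(\tilde\gamma(t),x)^2\leq C\mathcal{A}$. For $t=1$ this bounds $\dist(f(x),y)^2$. The square root of a non-negative smooth map on $M$ is Lipschitz, so $W(x)\leq2W(\tilde\gamma(t))+C\mathcal{A}$. Multiplying by $\beta(t)$ and integrating gives $W(x)\leq C\mathcal{A}$.
\end{proof}

\begin{prop}\label{PropReal}
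Let $J\subset\{1,2,\dots\}$. Suppose that, in a model on $M$, disjoint sets $K_j$ lock frequencies $\lambda_j$, $j\in J$. Let $Z\subset(\TT)^J$ be the closed subgroup generated by $\lambda=(\lambda_j)$. Then the Hamiltonian \eqref{Lag} has a solution $u\in\Omega(\LO)$ such that $\LO_{|\omega(u)}$ is conjugate to the translation by $\lambda$ on $Z$.
\end{prop}

\begin{proof}
Let $\chi_j$ be the map in \eqref{Lock}, normalized to vanish at a point of $K_j\cap\MM$. Define $\psi_j=\cos(2\pi\chi_j)$ on $K_j$ and $\psi_j=0$ on $K\setminus K_j$.

For $x,y\in\MM$, every chain of length $n$ from $f^{-n}x$ to $y$ satisfies $\psi_j(y)-\psi_j(x)\leq C\En$, with $C$ depending on $j$. This follows from \eqref{Lock} if both points are in $K_j$, from Remark \ref{RemConf} if exactly one is, and is trivial otherwise. By \eqref{Action}, there is $C_j\geq1$ such that $\psi_j(y)-\psi_j(x)\leq C_jh^n(f^{-n}x,y)$ for all $n$. The right side tends to $C_j\uk(x,y)$ by Theorem \ref{ThmConj}, and $\uk\geq0$.

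For $\vartheta\in Z$, define on $\MM$ the map
\[
\Psi(\vartheta)=\sum_{j\in J}2^{-j}C_j^{-1}\,\mathbf{1}_{K_j}\cos\big(2\pi(\chi_j-\vartheta_j)\big).
\]
We have shown that $\Psi(0)$ is $\uk$-dominated. So it is the restriction of some $u\in\Omega(\LO)$. By \eqref{Calib}, the restriction of $\LO^nu$ is $\Psi(0)\circ f^{-n}=\Psi(n\lambda)$.

The map $\Psi$ is continuous for the uniform norm. It is also injective. Indeed, $\Psi(\vartheta)=\Psi(\vartheta')$ gives $\cos2\pi(n\lambda_j-\vartheta_j)=\cos2\pi(n\lambda_j-\vartheta'_j)$ for all $n$, and letting $n\lambda_j$ tend to $\vartheta_j$ gives $\vartheta_j'=\vartheta_j$. Since restriction to $\MM$ is an isometry on $\Omega(\LO)$, the map $\Psi$ provides the conjugacy.
\end{proof}

The next theorem is proved in Section \ref{SecConstr}.

\begin{theo}\label{ThmModel}
For every sequence $(\lambda_j)_{j\geq1}$ in $\TT$, there is a model on $\R^3$ in which disjoint sets $K_j$ lock the frequencies $\lambda_j$.

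If $\lambda_1=0$, the map $\chi:K_1\to\TT$ can be chosen continuous and onto, and such that each fibre contains a point that belongs to all the non-empty closed invariant subsets of this fibre.
\end{theo}

\begin{proof}[End of the proof of Theorem \ref{ThmMain}]
It remains to prove (iii)$\Rightarrow$(ii). A compact metrizable abelian group has countably many characters, and they separate points. So every minimal rotation is conjugate to a translation as in Proposition \ref{PropReal}. For an odometer, the characters have finite image, so the $\lambda_j$ are rational.

A periodic orbit of period $p$ that is isolated in $K$ locks every multiple of $1/p$, because chains of small energy follow it. For $d=1$ and a cycle of length $p$, it suffices to take $X=1/p$ and $W(x)=\sin^2(\pi px)$.

For $d=2$, take disjoint discs that shrink to a point $x_\infty$ outside them. Let $X_j$ be an autonomous vector field supported in the $j$-th disc, with a closed orbit of minimal period $1$. Choose integers $p_j$ with $p_j\lambda_j=0$, so large that $X=\sum X_j/p_j$ converges in $C^\infty$. Let $K_j$ be an $f$-orbit on the $j$-th closed orbit, and let $W$ vanish exactly on $\{x_\infty\}\cup\bigcup K_j$. Then $K_j$ locks $\lambda_j$.

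For $d\geq3$, identify an open subset of $M$ with $\R^3\times\R^{d-3}$, and take the model of Theorem \ref{ThmModel}. Choose a vector field on $M$ equal to $(X,0)$ on a large ball. Choose a smooth map equal to $W(x)+|x'|^2$ near $K\times\{0\}$ and positive elsewhere. Chains of small energy stay near $K\times\{0\}$ and project to chains in $\R^3$ of energy at most $C\En$. So $K_j\times\{0\}$ locks $\lambda_j$.

In all cases Proposition \ref{PropReal} applies.
\end{proof}

\section{A Smooth Model in Dimension Three}\label{SecConstr}

We first describe the idea. The set $K$ is an intersection of nested boxes, and the address of a point lists the digits of $\chi$. A box of level $m$ has thickness at least $r_m$, so jumping out of it costs about $r_m^2$ or more. In dimension three there is room for far more than $r_m^{-2}$ boxes. The $m$-th digit can therefore have a weight much smaller than this cost, as in Whitney's example.

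The difficulty is that a chain can also drift slowly across a gap, and a smooth $W$ is too flat to prevent this at scale $r_m$. We therefore shape the boxes as needles and make their long axis change with time. At regular times, the needles of most levels point in the same direction. A box of level $m$ then has length at least $\rho_m$ in that direction, with $r_m=o(\rho_m^k)$ for every $k$. At those times a smooth function of one coordinate can inspect the box, and a $C^\infty$-small shear can rearrange its content. These rearrangements in turn change the axes at the next level.

Nested constructions of this kind go back to \cite{BF}. Producing large effects from small perturbations by rescaling is familiar from renormalization near the identity, see \cite{BGH} and its references.

For $m\geq1$ we set
\begin{equation}\label{Param}
a_m=\frac{2^{-60}}{m},\quad b_m=2^{-\lceil\sqrt m\rceil}a_m,\quad N_m=\frac{128}{b_m^2},\quad P_m=N_1\cdots N_m,\quad r_m=2^{-m}b_1\cdots b_m .
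\end{equation}
The $N_m$ are integers, and $\log(1/b_m)$ is comparable to $\sqrt m$.

\subsection{The Symbolic Model}

Represent $\lambda_j$ in $[0,1)$ and expand
\[
\theta_j:=\frac{\lambda_j}{4^jP_j}=\sum_{m>j}\frac{\Theta_m(j)}{4^mP_m},\qquad \Theta_m(j)\in\{0,\dots,4N_m-1\}.
\]
Set $\Theta_m(j)=0$ for $m\leq j$, so that $\Theta_m(\min(j,m))=\Theta_m(j)$. It suffices to lock $\theta_j$, since multiplying $\chi$ by the integer $4^jP_j$ then locks $\lambda_j$. We build an adding machine whose carries are passed on with a delay.

A \emph{symbol of level $m$} is a quadruple
\[
s=(j,c,q,\kappa)\in\{1,\dots,m\}\times\Z/4\Z\times\{0,\dots,N_m-1\}\times\{-1,\dots,4\}.
\]
Its entries are called the label, the phase, the digit and the carry. Define
\[
\inc_m(j,c,\kappa^+)=1,\ -1,\ \Theta_m(j),\ \kappa^+\qquad\text{for } c=0,\ 1,\ 2,\ 3\text{ respectively.}
\]
Let $s^+$ be a symbol of level $m+1$, with label $j^+$ and carry $\kappa^+$. The pair $(s,s^+)$ is \emph{admissible} if
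\[
j=\min(j^+,m)\qquad\text{and}\qquad0\leq q+N_m\kappa-\inc_m(j,c-1,\kappa^+)<N_m .
\]
The \emph{successor} of $s$ is then the symbol $s'=(j,c+1,q',\kappa')$ defined by
\[
q'+N_m\kappa'=q+\inc_m(j,c,\kappa^+).
\]
Given $s^+$, each choice of $(c,q)$ determines exactly one admissible $s$, and the successor map permutes these symbols.

Let $\Sigma$ be the compact set of sequences $z=(s_m)_{m\geq1}$, with $s_m=(j_m,c_m,q_m,\kappa_m)$ of level $m$, whose consecutive pairs are all admissible. Let $\Sigma_j=\{z:j_{j+1}=j\}$. On this set $j_m=\min(j,m)$ for all $m$. The sets $\Sigma_j$ are disjoint, open and closed. They are non-empty by compactness, since any symbol can be completed downwards to level $1$.

Let $\mathcal{S}_m$ be the set of symbols of level $m$ that occur in $\Sigma$. From now on we use only these. Every finite admissible sequence $(s_1,\dots,s_m)$ then extends to an element of $\Sigma$. If $(s,s^+)\in\mathcal{S}_m\times\mathcal{S}_{m+1}$ is admissible, the successor of $s$ is in $\mathcal{S}_m$.

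\paragraph{The clock.} For $m\geq2$, let
\[
\nu_m^-=3\cdot4^{m-2},\qquad\nu_m^+=\nu_m^-+\tfrac23(4^{m-2}-1).
\]
Their $m-1$ digits in base $4$, starting with the lowest, are $(0,\dots,0,3)$ and $(2,\dots,2,3)$. The \emph{clock} of $z\in\Sigma$ is the $2$-adic integer $n=\sum_{m\geq1}n_m4^{m-1}$, with $n_m\in\{0,1,2,3\}$, defined inductively by $n_1=c_1$ and
\[
n_m=c_m\ \text{ if }\ (n\bmod4^{m-1})\leq\nu_m^+,\qquad n_m=c_m-1 \bmod 4\ \text{ otherwise.}
\]
The first $m$ symbols determine $n\bmod 4^m$.

A level $m\geq2$ is \emph{active} if $n_1,\dots,n_{m-2}\leq2$ and $n_{m-1}=3$. Its \emph{word} is then $(n_1,\dots,n_{m-2})$. At most one level is active. A level $m\geq2$ is \emph{in transit} if $\nu_m^-<(n\bmod4^{m-1})\leq\nu_m^+$. Every other level is \emph{at rest}; in particular levels $1$ and $2$ always are. A level $m$ is active or in transit exactly when $(n\bmod 4^{m-1})\in[\nu_m^-,\nu_m^+]$. This forces $n_{m-1}=3$, and $n_{m-2}\leq2$ if $m\geq3$. Hence:
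\begin{enumerate}[label=(C\arabic*)]
\item If level $m$ is active or in transit, then levels $m\pm1$ are at rest and inactive.
\item If $n_1,\dots,n_{m-1}\leq2$, then every level $k\leq m$ is at rest and has phase $c_k=n_k$.
\end{enumerate}

We define $g:\Sigma\to\Sigma$ in two steps. First, if $(n\bmod4^{m-1})=\nu_m^+$ for some $m\geq2$, we replace $s_m$ by its successor. This level is the active one. The pair $(s_{m-1},s_m)$ remains admissible, because $c_{m-1}=3$ and the condition then does not involve $\kappa_m$. Second, in all cases, we replace $s_1$ by its successor. The clock of $gz$ is $n+1$. Both steps can be undone, so $g$ is a homeomorphism. It preserves each $\Sigma_j$.

\begin{lem}\label{LemChi}
For each $j$ there is a map $\chi:\Sigma_j\to\TT$ such that $\chi\circ g=\chi+\theta_j$ and
\begin{equation}\label{ChiMod}
|\chi(z)-\chi(z')|\leq40/P_m\quad\text{whenever $z$ and $z'$ have the same first $m$ symbols.}
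\end{equation}
If $\theta_1=0$, then $\chi:\Sigma_1\to\TT$ is onto, and each fibre contains a point that belongs to all its non-empty closed invariant subsets.
\end{lem}

\begin{proof}
Let $m\geq3$. After a replacement of $s_m$, the next replacement of $s_{m-1}$ is the one made with $c_{m-1}=3$, and it uses the new carry $\kappa_m$. Let $p_m(n)=1$ in between, that is, when $\nu_m^+<(n\bmod4^{m-1})\leq\nu_m^-+\nu_{m-1}^+$, and let $p_m(n)=0$ otherwise. Set $p_1=p_2=0$; the carry of level $2$ is used in the step that creates it. Define
\[
F(z)=\sum_{m\geq1}\frac{q_m+p_m(n)N_m\kappa_m}{P_m}\in\TT .
\]
Passing on a carry does not change $F$, and the carry of level $1$ is irrelevant modulo $1$. Hence $F(gz)-F(z)=\sum_m\xi_m(n)/P_m$, where $\xi_m(n)$ equals $1$, $-1$ or $\Theta_m(j)$ if $s_m$ is replaced while $c_m=0$, $1$ or $2$, and equals $0$ otherwise. The map $\xi_m$ is $4^m$-periodic, with sum $\Theta_m(j)$ over a period. Set
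\[
\Xi_m(n)=\sum_{0\leq t<(n\bmod4^m)}\big(\xi_m(t)-4^{-m}\Theta_m(j)\big),\qquad\chi(z)=F(z)-\sum_{m\geq1}\frac{\Xi_m(n)}{P_m}.
\]
Then $\chi\circ g=\chi+\theta_j$. The $m$-th term of $\chi$ depends only on the first $m$ symbols, and its absolute value is at most $9N_m/P_m$. This gives \eqref{ChiMod}.

Suppose that $\theta_1=0$, and let $n$ have all its digits in $\{1,2\}$. The points of $\Sigma_1$ with clock $n$ are parametrized bijectively by their digits $(q_m)$, which are arbitrary and determine the carries. On these points
\[
\chi=\sum_m q_m/P_m-\sum_{m:\,n_m=1}1/P_m .
\]
The last sum takes uncountably many values as $n$ varies. Given $\vartheta\in\TT$, choose $n$ such that $\vartheta$ plus this sum is irrational. Then exactly one point of $\chi^{-1}(\vartheta)$ has clock $n$. Since $n\mapsto n+1$ is minimal, every non-empty closed invariant subset of $\chi^{-1}(\vartheta)$ contains this point.
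\end{proof}

\subsection{Boxes and Shears}

We index the coordinates of $\R^3$ by $i\in\{0,1,2\}$, with basis $e_i$ and projections $\pi_i$. In the rest of this section we use the maximum norm. We set $Q=[-1,1]^3$ and $\eps=1/100$. A \emph{shear of direction $i$} is a diffeomorphism $y\mapsto y+\phi(y_i)$, where $\phi:\R\to e_i^\perp$ is smooth with compact support.

To $s\in\mathcal{S}_m$ of phase $c\in\{0,1,2,3\}$ we attach an affine map $A_s$. Its linear part is diagonal, with entry $a_m$ in position $c\bmod3$ and $b_m$ in the other two. We choose the translation parts so that:
\begin{enumerate}[label=(G\arabic*)]
\item The boxes $A_s(10Q)$, $s\in\mathcal{S}_m$, are disjoint and contained in $\eps Q$.
\item For $s,\tilde s\in\mathcal{S}_m$ and each $i$, either $s$ and $\tilde s$ have the same phase and $\pi_iA_s=\pi_iA_{\tilde s}$, or the intervals $\pi_iA_s(10Q)$ and $\pi_iA_{\tilde s}(10Q)$ are at distance at least $b_m$.
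\end{enumerate}
To do this, take four intervals $J_c\subset[-\eps,\eps]$ of length $\eps/4$, at mutual distance at least $\eps/4$. Place the boxes of phase $c$ in $J_c^3$, on a product grid of steps $21a_m$ and $21b_m$. There is room for at least $(\eps/168)^3/(a_mb_m^2)$ boxes. This exceeds $6mN_m$, which bounds the number of symbols of phase $c$. This count is where we need three dimensions.

An \emph{$m$-cell} is a product $I_0\times I_1\times I_2$, where each $I_i$ has the form $\pi_iA_sA_{s^+}(10Q)$ for some $(s,s^+)\in\mathcal{S}_m\times\mathcal{S}_{m+1}$ that may depend on $i$. On each axis, two such intervals are equal or at distance at least $b_mb_{m+1}$. The cells $A_sA_{s^+}(10Q)$ with $(s,s^+)$ admissible are \emph{true}, and the others are \emph{false}.

\begin{lem}[Transport]\label{LemTransport}
For each $m\geq1$ there is a list of $R_m\leq2+18|\mathcal{S}_m||\mathcal{S}_{m+1}|$ shears with the following properties, where $U_r$ denotes the composition of the first $r$ of them.
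\begin{enumerate}
\item Their profiles $\phi$ are supported in $(-1,1)$ and satisfy $|\phi|\leq1$ and $\Vert\phi\Vert_{C^k}\leq C_kb_{m+1}^{-2k}$, with $C_k$ independent of $m$.
\item Each $U_r$ sends every $m$-cell into $Q$.
\item On the true cell of $(s,s^+)$ we have $U_r=G\circ A_s^{-1}$, where $G$ is affine, $\Vert DG\Vert\leq2a_m$ and $\Vert DG^{-1}\Vert\leq2/b_m$. For $r=R_m$ we have $G=A_{s'}$, where $s'$ is the successor of $s$.
\item On a false cell, each $U_r$ is a translation, and $U_{R_m}$ sends the cell into $\{y_0\geq19\eps\}$.
\end{enumerate}
\end{lem}

\begin{proof}
We first show how to extract a single cell $\cell=I_0\times I_1\times I_2$. Consider three shears:
\begin{itemize}[label=-]
\item $F_0$ adds $3\eps e_1$ where $y_0\in I_0$;
\item $F_1$ adds $3\eps e_2$ where $y_1\in I_1+3\eps$;
\item $F_2$ adds $3\eps(e_0+e_1)$ where $y_2\in I_2+3\eps$.
\end{itemize}
Each profile is cut off within distance $b_mb_{m+1}/2$ of its interval. The composition $\Ex_\cell=F_0^{-1}F_1^{-1}F_2F_1F_0$ translates $\cell$ by $\mathbf{u}=(3\eps,6\eps,3\eps)$ and fixes every other cell pointwise. At each stage, all cells are translated and remain in $8\eps Q$. The profiles are supported in $(-2\eps,5\eps)$.

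The list starts with two shears that translate $\eps Q$ by $\mathbf{v}=(20\eps,20\eps,20\eps)$. We then treat the true cells one at a time. Let $\cell$ be the cell of $(s,s^+)$, and $\cell'$ that of $(s',s^+)$.

\emph{Five shears.} We apply $\Ex_\cell$, conjugated by the translation by $\mathbf{v}$. Our cell is now in $\mathbf{v}+\mathbf{u}+\eps Q$. Every other cell is in $\eps Q$ or in $\mathbf{v}+\eps Q$. So each projection of our cell is at distance at least $\eps$ from the corresponding projections of the others.

\emph{Six shears.} Let $D$ and $D'$ be the linear parts of $A_s$ and $A_{s'}$. If they differ, then $D'=ODO^{-1}$ for a quarter turn $O$ of a coordinate plane. Using
\[
\begin{pmatrix}0&\mp1\\\pm1&0\end{pmatrix}=
\begin{pmatrix}1&\mp1\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\\pm1&1\end{pmatrix}
\begin{pmatrix}1&\mp1\\0&1\end{pmatrix},
\]
write $O^{-1}=E_3E_2E_1$ and $O=E_6E_5E_4$ with elementary matrices. The partial products and their inverses have norm at most $2$. We apply in turn, about the centre $p$ of our cell, the elementary matrices
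\[
DE_1D^{-1},\quad DE_2D^{-1},\quad DE_3D^{-1},\quad E_4,\quad E_5,\quad E_6 .
\]
This changes $DG$ from $D$ to $D'$ within the bounds of item 3, and the cell stays in $p+20a_mQ$. Each of these maps adds $\tau(y_i-p_i)$ to another coordinate, with $|\tau|\leq1/b_m$. We multiply this profile by $\zeta((1+|\tau|)(y_i-p_i))$, where $\zeta$ is a fixed bump function equal to $1$ on $[-\eps/4,\eps/4]$ and supported in $[-\eps/2,\eps/2]$. The resulting shear is unchanged on our cell and fixes the others.

\emph{Two shears.} We translate our cell onto $\cell'+\mathbf{u}$. A shear of direction $0$ adjusts the coordinates $1$ and $2$, after which $y_1\in[5\eps,7\eps]$ on the cell. A shear of direction $1$ then adjusts the coordinate $0$. Both are cut off by translates of $\zeta$ and fix the other cells.

\emph{Five shears.} We apply $\Ex_{\cell'}^{-1}$. It fixes $\mathbf{v}+\eps Q$. It also fixes the cells already treated, which occupy cells other than $\cell'$ because the successor map is injective.

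At the end, the false cells are still in $\mathbf{v}+\eps Q$. All cells remain in $30\eps Q$ throughout, and the bounds of item 1 follow from the choice of the cut-offs.
\end{proof}

\subsection{The Diffeomorphism}

Set
\[
l_m=m-\lceil m^{2/3}\rceil,\qquad\rho_m=a_1\cdots a_{l_m}\,b_m^{\,m-l_m}.
\]
The sequence $l_m$ is non-decreasing. By \eqref{Param}, for large $m$,
\begin{equation}\label{Scales}
\log(1/\rho_m)\leq Cm^{7/6},\qquad b_1\cdots b_{l_m}\leq\exp(-m^{3/2}/C).
\end{equation}
An \emph{$m$-port of direction $i$} is a word $w\in\{0,1,2\}^{m-1}$ whose first $l_m$ letters equal $i$. Since $\log R_{m+1}=O(\sqrt m)$, we can fix $m_0\geq4$ such that $l_m\geq1$ and $3^{m-1-l_m}\geq R_{m+1}+2$ for all $m\geq m_0$. We order words by the value of $\sum_kw_k4^{k-1}$. For $m\geq m_0$, the $m$-ports then come in $3^{m-1-l_m}$ consecutive triples, each with directions $0,1,2$.

For each $m\geq1$, we distribute the shears of level $m+1$ given by Lemma \ref{LemTransport} among maps $T_w$, $w\in\{0,1,2\}^{m-1}$.
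\begin{itemize}[label=-]
\item If $m\geq m_0$, the $r$-th shear is $T_w$, where $w$ is the port of the same direction in the $(r+1)$-th triple. All other $T_w$ are the identity. In particular, the first and last triples receive no shear.
\item If $m<m_0$, then $T_w$ is the composition of the whole list for $w=(2,\dots,2)$, and the identity otherwise.
\end{itemize}

A \emph{chart of type $w$} is a map $A=A_{s_1}\cdots A_{s_m}$, where the symbols $s_k\in\mathcal{S}_k$ have phases $(w,3)$. Its linear part is diagonal and depends only on $w$. No word $(w,3)$ is a proper prefix of another. So by (G1) and (G2), two intervals $\pi_iA(10Q)$ and $\pi_i\tilde A(10Q)$ are disjoint, unless the two charts have the same type and $\pi_iA=\pi_i\tilde A$.

The \emph{lift} of a shear $y\mapsto y+\phi(y_i)$ that occurs in $T_w$ is the shear $x\mapsto x+\Phi(x_i)$, where
\[
\Phi(x_i)=DA\cdot\phi\big((A^{-1}x)_i\big)\quad\text{if $x_i\in\pi_iA(10Q)$ for a chart $A$ of type $w$,}
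\]
and $\Phi=0$ elsewhere. It is well defined and smooth. On $A(10Q)$, it is the conjugate of the given shear by $A$. Profiles attached to different words have disjoint supports on each axis.

Let $w$ be an $m$-port of direction $i$, with $m\geq m_0$. The $i$-th entry of $DA$ is at least $\rho_m$, and the other two are at most $b_1\cdots b_{l_m}$. Since $\phi$ takes values in $e_i^\perp$, \eqref{Scales} gives, for large $m$,
\[
\Vert\Phi\Vert_{C^k}\leq C_k\,b_1\cdots b_{l_m}\,(\rho_mb_{m+2}^2)^{-k}\leq C_k\exp\big(-m^{3/2}/C+Ckm^{7/6}\big).
\]
There are at most $3^m$ such words. So the sum of these profiles, over all $m\geq m_0$ and all $m$-ports of direction $i$, converges in $C^\infty$. It defines a shear $S_i$ of direction $i$.

Let $S$ be obtained by applying, in their order, the finitely many lifts with $m<m_0$, and then $S_0,S_1,S_2$. Let $U$ be the composition of the list of level $1$. We set
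\[
f=U\circ S .
\]
This is a finite composition of smooth shears, and a shear is the time-one map of the vector field given by its profile. We concatenate these vector fields smoothly in time and cut them off far away. We obtain a compactly supported smooth $1$-periodic vector field $X$ whose time-one map equals $f$ on $10Q$. We keep the name $f$ for this map.

\paragraph{The invariant set.} Let $z\in\Sigma$ have clock $n$. If level $m$ is at rest, set $G_m(z)=A_{s_m}$. If it is in transit, let $U_r$ be the ordered composition of the maps $T_w$ with $w\in\{0,1,2\}^{m-2}$ and $\sum w_k4^{k-1}<(n\bmod4^{m-2})$. Then let $G_m(z)$ be the map $G$ that Lemma \ref{LemTransport} attaches to $U_r$ and $(s_m,s_{m+1})$. Define
\[
\Gamma_m(z)=G_1(z)\cdots G_m(z),\qquad\text{so that}\qquad\Vert D\Gamma_m(z)^{-1}\Vert\leq1/r_m .
\]
If level $m$ is at rest, $\Gamma_m(z)$ depends only on the first $m$ symbols. By (C1), one of any two consecutive levels is at rest. By (G1) and Lemma \ref{LemTransport},
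\begin{equation}\label{Nested}
\Gamma_{m'}(z)(10Q)\subset\Gamma_m(z)(Q)\qquad\text{if the levels $m<m'$ are at rest.}
\end{equation}
These sets shrink to a point $\iota(z)$, uniformly in $z$, and $\iota$ is continuous. We set $K=\iota(\Sigma)$ and $K_j=\iota(\Sigma_j)$. We say that $x\in\R^3$ is \emph{$m$-close} to $z$ if $x\in\Gamma_k(z)(10Q)$ for some level $k\geq m$ at rest.

\begin{lem}\label{LemSep}
If a point is $m$-close to both $z$ and $z'$, then $z$ and $z'$ have the same first $m$ symbols. In particular, $\iota$ is injective.
\end{lem}

\begin{proof}
Suppose that the first $k<m$ symbols agree, and that $k=0$ or level $k$ is at rest. Then $\Gamma_k(z)=\Gamma_k(z')$, with $\Gamma_0=\mathrm{id}$, and the clocks agree modulo $4^k$. If level $k+1$ is at rest, \eqref{Nested} and (G1) show that the symbols of level $k+1$ agree. If it is in transit, level $k+2$ is at rest. The two true $(k+1)$-cells then have intersecting images under the same bijection $U_r$, so the symbols of levels $k+1$ and $k+2$ agree. We conclude by induction.
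\end{proof}

We say that $z$ is \emph{at an $m$-port} if $(n_1,\dots,n_{m-1})$ is an $m$-port.

\begin{lem}\label{LemStep}
Let the level $m\geq m_0$ of $z$ be at rest and inactive, and let $y\in9Q$. Then level $m$ of $gz$ is at rest, and $f(\Gamma_m(z)y)=\Gamma_m(gz)y'$ with $|y'-y|\leq1$. If $z$ is not at an $m$-port, then $y'=y$. If level $m+1$ is active with word $w$, then $y'=T_wy$.
\end{lem}

\begin{proof}
A level enters or leaves transit only at a step where it is active. With (C1), this shows that $G_k(gz)=G_k(z)$ unless $k=1$ or $k$ is active. Let $x=\Gamma_m(z)y$.

Suppose first that one of $n_1,\dots,n_{m-1}$ equals $3$. Then a level $k<m$ is active, with some word $w$. By (C1) and (C2), $\Gamma_{k-1}(z)$ is a chart of type $w$ and level $k+1$ is at rest. In this chart, $x$ lies in $G_k(z)G_{k+1}(z)(10Q)$, the current image of the true cell of $(s_k,s_{k+1})$. It stays in $Q$ while the shears of $T_w$ are applied, so no lift attached to another word moves it. Thus $S$ replaces the factor $G_k(z)$ by $G_k(gz)$ and leaves $y$ unchanged.

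Suppose next that $n_1,\dots,n_{m-1}\leq2$, so that $\Gamma_m(z)=A_{s_1}\cdots A_{s_m}$. By (G1) and (G2), a lift attached to a word $w'$ can move a point of $\Gamma_m(z)(10Q)$ only if $(w',3)$ begins with $(n_1,\dots,n_m)$. Then $w'$ is an $m'$-port for some $m'\geq m$. Since $l_{m'}\geq l_m$, the point $z$ is at an $m$-port, and the lift has direction $n_1$. As the supports are disjoint, at most one lift moves $x$. In the chart $\Gamma_m(z)$, its displacement is at most $|\phi|\leq1$. If $n_m=3$, the only possible word is $w'=(n_1,\dots,n_{m-1})$, and $y'=T_{w'}y$.

In both cases, $Sx$ lies in the true $1$-cell of the first two symbols, where $s_2$ has been replaced if level $2$ was active. So $U$ replaces $G_1(z)$ by $G_1(gz)$.
\end{proof}

The lemma applies to infinitely many levels of each $z$, and it gives $f(\iota z)\in\Gamma_m(gz)(2Q)$ for those levels. Hence
\begin{equation}\label{Conj}
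f\circ\iota=\iota\circ g .
\end{equation}
So the sets $K_j$ are disjoint, invariant, and open and closed in $K$. We regard $\chi$ as a map on $K_j$.

\subsection{The Potential}

Set $\eta_m=16^{-m}r_{m+1}^2$. For $m\geq m_0$, choose smooth maps $\zeta_{m,i}:\R\to[0,1]$ that vanish on $\pi_iK$ and equal $1$ at distance at least $\rho_mb_{m+1}b_{m+2}$ from it. By convolution, we can arrange that $\Vert\zeta_{m,i}\Vert_{C^k}\leq C_k(\rho_mb_{m+1}b_{m+2})^{-k}$. Let $W_0\geq0$ be smooth, with zero set $K$, and equal to $1$ outside a compact set. We define
\[
W(x)=W_0(x)+\sum_{m\geq m_0}\eta_m\sum_{i=0}^2\zeta_{m,i}(x_i).
\]
The series converges in $C^\infty$ by \eqref{Scales}, since $\eta_m\leq b_1\cdots b_{l_m}$. So $(X,W)$ is a model.

\begin{lem}[Inspection]\label{LemInspect}
Let $m\geq m_0$, let $z$ be at an $m$-port of direction $i$, and let $y\in9Q$ satisfy $W(\Gamma_m(z)y)<\eta_m$. Then there is $z^*\in\Sigma$, with the same clock as $z$ modulo $4^m$, such that the point $y^*=\Gamma_m(z^*)^{-1}\iota(z^*)\in Q$ satisfies
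\[
|y_i-y_i^*|<b_{m+1}b_{m+2}.
\]
In particular $|y_i|\leq2$.
\end{lem}

\begin{proof}
Let $x=\Gamma_m(z)y$. Since $\zeta_{m,i}(x_i)<1$, there is $z^*\in\Sigma$ with $|x_i-\iota(z^*)_i|<\rho_mb_{m+1}b_{m+2}$. The linear part of $\Gamma_m(z)=A_{s_1}\cdots A_{s_m}$ is diagonal, with $i$-th entry at least $\rho_m$. Hence $\iota(z^*)_i\in\pi_i\Gamma_m(z)(10Q)$.

We claim that $n_k^*=n_k$ and $\pi_iG_k(z^*)=\pi_iA_{s_k}$ for all $k\leq m$, where stars refer to $z^*$. If this holds below $k$, then by (C2) level $k$ of $z^*$ is at rest with phase $n^*_k$. The intervals $\pi_iA_{s_k^*}(10Q)$ and $\pi_iA_{s_k}(10Q)$ then meet, and (G2) gives the claim for $k$. Therefore $\pi_i\Gamma_m(z^*)=\pi_i\Gamma_m(z)$. Dividing by the slope of this map gives the result.
\end{proof}

\subsection{The Energy Estimate}

A chain is \emph{$m$-accurate} on $[t_0,t_1]$ if $\En_t<\eta_m$ for $t_0\leq t<t_1$. It is then also $k$-accurate for $k\leq m$, and
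\begin{equation}\label{Err}
|x_{t+1}-f(x_t)|\leq4^{-m}r_{m+1}.
\end{equation}
Below, $(z_t)$ and $(z'_t)$ denote orbits of $g$. The first lemma says that an accurate chain cannot leave a box at rest.

\begin{lem}\label{LemHold}
Let $m\geq m_0$, and let $(x_t)$ be $m$-accurate on $[t_0,t_1]$. Suppose that level $m$ of $z_t$ is at rest for $t=t_0$ and inactive for $t_0\leq t<t_1$. If $x_{t_0}\in\Gamma_m(z_{t_0})(4Q)$, then $x_t\in\Gamma_m(z_t)(8Q)$ for $t_0\leq t\leq t_1$.
\end{lem}

\begin{proof}
Level $m$ stays at rest, and $t_1-t_0<4^{m-1}$. Let $y_t=\Gamma_m(z_t)^{-1}x_t$. In these coordinates, the errors \eqref{Err} add up to less than $1$.

Assume the conclusion before time $t$, and fix $i$. Let $t'$ be the last time in $[t_0,t)$ at which the orbit is at an $m$-port of direction $i$, or $t'=t_0$ if there is none. Then $|\pi_iy_{t'}|\leq4$, by Lemma \ref{LemInspect} or by hypothesis. The directions of successive $m$-ports cycle through $0,1,2$, so $[t',t)$ contains at most three of them. Lemma \ref{LemStep} gives $|\pi_iy_t|\leq4+3+1$.
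\end{proof}

The second lemma says that a chain which remains accurate during a transit must carry a correct symbol at the next level.

\begin{lem}\label{LemClimb}
Let $m>m_0$. Suppose that level $m$ of $z_{t_0}$ is at rest and that $x_{t_0}\in\Gamma_m(z_{t_0})(4Q)$. Let $t_1\geq t_0$ be the first time at which level $m$ is active, and let $t_2=t_1+\nu_m^+-\nu_m^-+1$. Then
\[
4^{m-3}\leq t_2-t_0\leq4^{m-1}.
\]
If $(x_t)$ is $m$-accurate on $[t_0,t_2]$, there is an orbit $(z_t')$ such that:
\begin{enumerate}
\item $z'_{t_1}$ and $z_{t_1}$ have the same first $m$ symbols;
\item for $t_0\leq t\leq t_2$, the point $x_t$ is $m$-close to $z_t$ or to $z'_t$;
\item level $m+1$ of $z'_{t_2}$ is at rest, and $x_{t_2}\in\Gamma_{m+1}(z'_{t_2})(4Q)$.
\end{enumerate}
\end{lem}

\begin{proof}
On $[t_1,t_2)$, the clock runs from $\nu_m^-$ to $\nu_m^+$ modulo $4^{m-1}$. This gives the bounds on $t_2-t_0$. By Lemma \ref{LemHold}, $x_t\in\Gamma_m(z_t)(8Q)$ on $[t_0,t_1]$. By (C1) and \eqref{Nested}, the same lemma applies to level $m-1$ on $[t_1,t_2]$. So $y_t=\Gamma_{m-1}(z_t)^{-1}x_t$ lies in $8Q$ on this interval.

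Write $b=b_mb_{m+1}$. By Lemma \ref{LemStep} and \eqref{Err}, for $t_1\leq t<t_2$ we have
\begin{equation}\label{Rec}
y_{t+1}=T_{(t)}y_t+\delta_t,\qquad\sum_t|\delta_t|\leq4^{m-2}\,4^{-m}\,\frac{r_{m+1}}{r_{m-1}}=\frac b{64}.
\end{equation}
Here $T_{(t)}=T_w$ if level $m$ is active with word $w$, and $T_{(t)}$ is the identity otherwise. So the shears of level $m$ are applied in their order.

\emph{The point $y_{t_1}$ lies in a cell.} Consider the port of direction $i$ in the first triple of $(m-1)$-ports, and apply Lemma \ref{LemInspect} there at level $m-1$. No shear has been applied yet, and $z^*$ has the same clock modulo $4^{m-1}$. Hence $y^*\in A_{s_m^*}A_{s^*_{m+1}}(Q)$, and $|\pi_iy_{t_1}-y_i^*|<2b$ by \eqref{Rec}. The slope of $\pi_iA_{s_m^*}A_{s^*_{m+1}}$ is at least $b$, so $\pi_iy_{t_1}\in\pi_iA_{s_m^*}A_{s^*_{m+1}}(3Q)$. Doing this for $i=0,1,2$, we find an affine map $B$, with positive diagonal linear part, such that $B(10Q)$ is an $m$-cell and $y_{t_1}\in B(3Q)$.

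By Lemma \ref{LemTransport}, the map $T_{(t-1)}\cdots T_{(t_1)}B$ agrees on $10Q$ with an affine map $B_t$, and $\Vert DB_t^{-1}\Vert\leq2/b$. So \eqref{Rec} gives, by induction,
\begin{equation}\label{InCell}
y_t\in B_t(4Q)\qquad(t_1\leq t\leq t_2).
\end{equation}

\emph{This cell is true.} Apply Lemma \ref{LemInspect} at the time $t$ of the port of direction $0$ in the last triple. All the shears have now been applied. So $G_m(z^*)=A_{s}$ for some $s\in\mathcal{S}_m$, and $y^*\in\eps Q$. Hence $\pi_0y_t<2\eps$. By \eqref{InCell} and item 4 of Lemma \ref{LemTransport}, the cell is not false.

Let $s_1,\dots,s_m$ be the first symbols of $z_{t_1}$. Since $y_{t_1}\in A_{s_m}(8Q)$, (G1) shows that $B=A_{s_m}A_{s^+}$ for an admissible pair $(s_m,s^+)$. Choose $z'_{t_1}\in\Sigma$ beginning with $(s_1,\dots,s_m,s^+)$. The symbol of level $m-1$ is not replaced between $t_1$ and $t_2$, so $z_t$ and $z_t'$ keep the same first $m-1$ symbols. On $[t_1,t_2]$ we have $n_{m-1}=3$, so level $m+1$ of $z'_t$ is at rest and inactive. Thus $\Gamma_{m+1}(z'_t)=\Gamma_{m-1}(z_t)B_t$, and \eqref{InCell} concludes.
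\end{proof}

We now fix $j$ and set $m_1=\max(m_0,j)+1$. Membership in $\Sigma_j$ depends only on the first $m_1$ symbols. Let $\mathcal{N}$ be the set of points at distance less than $r_{m_1+1}$ from $K_j$. Each $x\in\mathcal{N}$ satisfies
\begin{equation}\label{Start}
x\in\Gamma_k(z)(2Q)\quad\text{for some $z\in\Sigma_j$ and some level $k\in\{m_1,m_1+1\}$ at rest.}
\end{equation}
By Lemma \ref{LemSep}, $\mathcal{N}\cap K=K_j$. We extend $\chi$ to $\mathcal{N}$ as follows. For $x\in\mathcal{N}\setminus K$, there is a largest $m$ such that $x$ is $m$-close to some $z$. This $z$ lies in $\Sigma_j$, and we set $\chi(x)=\chi(z)$ for one such choice. By Lemma \ref{LemSep} and \eqref{ChiMod},
\begin{equation}\label{ChiExt}
|\chi(x)-\chi(z)|\leq40/P_m\qquad\text{whenever $x\in\mathcal{N}$ is $m$-close to $z\in\Sigma_j$.}
\end{equation}

\begin{lem}\label{LemDrift}
Let $m>m_1$, and let $(x_t)$ be a chain in $\mathcal{N}$ that is $(m+5)$-accurate on $[0,4^{m+5}]$. Then any two values of $\chi(x_t)-t\theta_j$ for $4^m\leq t\leq2\cdot4^m$ differ by at most $280/P_m$.
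\end{lem}

\begin{proof}
Start from \eqref{Start} for $x_0$, at time $\tau_k=0$. Apply Lemma \ref{LemClimb} successively to the levels $k,k+1,\dots,m+4$. This gives times $\tau_k<\dots<\tau_{m+5}$ and orbits $z^{(k)},\dots,z^{(m+5)}$ in $\Sigma_j$, with
\[
\tau_m\leq4^m\qquad\text{and}\qquad4^{m+1}\leq\tau_{m+5}\leq4^{m+5}.
\]
For $\tau_m\leq t\leq\tau_{m+5}$, the point $x_t$ is $m$-close to $z^{(p)}_t$ for some $p\in\{m,\dots,m+5\}$. Each of the six quantities $\chi(z_t^{(p)})-t\theta_j$ is independent of $t$. Two consecutive ones differ by at most $40/P_m$, by \eqref{ChiMod} and item 1 of Lemma \ref{LemClimb}. We conclude with \eqref{ChiExt}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmModel}]
Let $(x_0,\dots,x_\ell)$ be a chain with both ends in $K_j$. We extend it to all $t\in\Z$ by orbits of $f$, which does not change its energy $\En$. By Remark \ref{RemConf}, we may assume that it stays in $\mathcal{N}$ and that $\En<\eta_{m_1+6}$.

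For $m>m_1$ and $p\in\Z$, call $[p4^m,(p+1)4^m]$ an interval of generation $m$. It is \emph{good} if the chain is $(m+5)$-accurate on the window $[(p-1)4^m,(p-1)4^m+4^{m+5}]$, and \emph{bad} otherwise. By Lemma \ref{LemDrift}, $\chi(x_t)-t\theta_j$ changes by at most $280/P_m$ across a good interval. Each time lies in at most $4^5+1$ windows of generation $m$. So at most $C\En/\eta_{m+5}$ intervals of generation $m$ are bad. All intervals of generation $m_1+1$ are good.

Take $m^*>m_1$ with $4^{m^*}\geq\ell$, and cut $[0,4^{m^*}]$ into its maximal good subintervals. Each is either the whole interval or one of the four children of a bad interval. Therefore
\[
|\chi(x_\ell)-\chi(x_0)-\ell\theta_j|\leq\frac{280}{P_{m^*}}+C\,\En\sum_{m>m_1}\frac1{\eta_{m+6}P_m}.
\]
By \eqref{Param}, $\eta_mP_m=2^{m-2}b_{m+1}^2$. Hence $\eta_{m+6}P_m\geq2^{m-C\sqrt m}$, and the series converges. Letting $m^*\to\infty$, we see that $K_j$ locks $\theta_j$, and hence $\lambda_j$.

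If $\lambda_1=0$, then $\theta_1=0$ and we keep the map $\chi$ itself. The last assertion of the theorem follows from Lemma \ref{LemChi} and \eqref{Conj}.
\end{proof}

\section{Applications}\label{SecAppl}

\subsection{Periodic and Quasi-Periodic Viscosity Solutions}

\begin{proof}[Proof of Corollary \ref{CorDense}]
If $d\leq2$, we saw in Section \ref{SecAction} that $\mathbb{G}$ is profinite. So it has arbitrarily small open subgroups $\mathbb{G}'$. For $\psi\in\dom(\uM,k_*)$, the map $\min_{\sigma'\in\mathbb{G}'}\psi\circ\sigma'$ is $k_*$-dominated and close to $\psi$. It is invariant under $\sigma^p$, where $p$ is the index of $\mathbb{G}'$. Theorem \ref{ThmConj} gives the density of periodic points.

If $d\geq3$, Theorem \ref{ThmMain} provides a $C^\infty$ Hamiltonian and a continuous injection $\vartheta\mapsto u_\vartheta$ of $\TT$ into $\Omega(\LO)$ such that $\LO u_\vartheta=u_{\vartheta+\lambda}$. The continuous map $\mathcal{U}(t,\vartheta,\cdot)=\LO^tu_{\vartheta-\lambda t}$, defined for $t\geq0$, is $1$-periodic in $t$. Its periodic extension yields the global solution $\mathcal{U}(t,\lambda t,x)$, with initial value $u_0$.

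If $\LO^pv=v$, then $\Vert u_{np\lambda}-u_0\Vert_\infty\leq2\Vert u_0-v\Vert_\infty$ for all $n\geq0$, because $\LO$ is non-expanding. The points $np\lambda$ are dense in $\TT$. Hence $\Vert u_0-v\Vert_\infty\geq\frac12\Vert u_{1/2}-u_0\Vert_\infty>0$.
\end{proof}

\subsection{The Autonomous Case: Mather's Problem}

For an autonomous Tonelli Lagrangian, the Peierls barrier is $h^\infty=\liminf_{t\to+\infty}h^t$. It satisfies the triangular inequality. The Aubry set is $\{x:h^\infty(x,x)=0\}$. The \emph{quotient Aubry set} is its metric quotient for the pseudometric $h^\infty(x,y)+h^\infty(y,x)$. It is compact.

\begin{proof}[Proof of Theorem \ref{ThmMather}]
Take the model of Theorem \ref{ThmModel} with $\lambda_1=0$, and its potential $V$. Identify an open subset of $M$ with $\TT\times\R^3\times\R^{d-4}$, with coordinates $(\tau,x,x')$. Consider the compact set
\[
\hat K=\{(\tau,f_\tau x,0):\tau\in[0,1],\ x\in K_1\}.
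\]
Let $Y$ be a smooth vector field on $M$ equal to $(1,X(\tau,x),0)$ near $\hat K$. Let $\hat V\geq0$ be a smooth map on $M$, with zero set $\hat K$, such that $\hat V\geq V(\tau,x)$ near $\hat K$. The Lagrangian
\[
L(q,v)=\tfrac12|v-Y(q)|^2+\hat V(q)
\]
is smooth and Tonelli. It is non-negative and vanishes along the orbits of $Y$ in $\hat K$, so its critical value is $0$. Since $\chi\circ f=\chi$, the map $\chi$ extends to a continuous $Y$-invariant map on $\hat K$. We claim that
\begin{equation}\label{AutLock}
|\chi(q')-\chi(q)|\leq C\,h^t(q,q')\qquad(q,q'\in\hat K,\ t>0).
\end{equation}

Let $\gamma$ join $q$ to $q'$ with action $\mathcal{A}$, which we may assume small. Extend $\gamma$ to $\R$ by orbits of $Y$; this does not change its action. On each time interval of length $1$, we have $\int|\dot\gamma-Y|\leq\sqrt{2\mathcal{A}}$, and $\hat V(\gamma)\leq\mathcal{A}$ at some time. By Gronwall's lemma, $\gamma$ stays close to $\hat K$. A real lift of its coordinate $\tau$ satisfies
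\begin{equation}\label{Tau}
|\tau(t')-\tau(t)-(t'-t)|\leq C\sqrt{\mathcal{A}\,|t'-t|}.
\end{equation}
So for each $k\in\Z$ there is a first time $t_k$ at which $\tau=k$, and $t_k<t_{k+1}\leq t_k+2$. Let $x_k$ be the coordinate $x$ of $\gamma(t_k)$, and let $\mathcal{A}_k$ be the action of $\gamma$ on $[t_k,t_{k+1}]$.

On this interval, set $\tilde x(t)=f_{\tau(t)-k}^{-1}\,x(t)$. This expression is constant along the orbits of $Y$, so $|\dot{\tilde x}|\leq C|\dot\gamma-Y|$ and $|\tilde x(t)-x_k|^2\leq C\mathcal{A}_k$. When $0\leq\tau-k\leq1$, we have $\hat V(\gamma)\geq\beta(\tau-k)W(\tilde x)$. By \eqref{Tau}, the integral of $\beta(\tau-k)$ over these times is bounded below by a positive constant. As in the proof of \eqref{Action}, we obtain
\[
|x_{k+1}-f(x_k)|^2+W(x_k)\leq C\mathcal{A}_k .
\]
So the chain $(x_k)$ has energy at most $C\mathcal{A}$. For large $k$, the points $x_{-k}$ and $x_k$ are in $K_1$, with $\chi(x_{-k})=\chi(q)$ and $\chi(x_k)=\chi(q')$. Now \eqref{Lock} with $\lambda=0$ gives \eqref{AutLock}.

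The same use of Gronwall's lemma shows that a curve of duration at least $1$ and of small action starts close to $\hat K$. So the Aubry set is contained in $\hat K$.

Conversely, let $q\in\hat K$. Let $q^*\in\{0\}\times K_1\times\{0\}$ be the point that Theorem \ref{ThmModel} provides in the fibre of $\chi(q)$. It lies in both the $\alpha$-limit set and the $\omega$-limit set of $q$ under $Y$. The orbit of $q$ has zero action and the maps $h^t$, $t\geq1$, are equi-Lipschitz. Hence $h^\infty(q,q^*)=h^\infty(q^*,q)=0$. By the triangular inequality, $h^\infty(q,q')=0$ whenever $\chi(q)=\chi(q')$.

The Aubry set is therefore $\hat K$. By \eqref{AutLock}, two of its points are at pseudodistance zero exactly when they lie in the same fibre of $\chi$. So $\chi$ induces a Lipschitz bijection from the quotient Aubry set onto $\TT$. By compactness, it is a homeomorphism.
\end{proof}

\end{document}
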